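\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Bh}{\mathcal{B}}
\newcommand{\Dh}{\mathcal{D}}
\newcommand{\Gh}{\mathcal{G}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Th}{\mathcal{T}}
\newcommand{\Yh}{\mathcal{Y}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\ep}{\mathfrak{p}}
\newcommand{\emm}{\mathfrak{m}}
\newcommand{\tA}{\tilde{A}}
\newcommand{\oF}{\overline{\F}}
\newcommand{\oV}{\overline{V}}
\newcommand{\oX}{\overline{X}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\rat}{\mathrm{rat}}
\newcommand{\spec}{\mathrm{spec}\,}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Pic}{\mathrm{Pic}}
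\newcommand{\RV}{\mathrm{RV}}
\newcommand{\Fr}{\mathrm{Fr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}
\newtheorem*{exmp}{Example}

\begin{document}
\title{Rational Witt spaces and \'etale cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

The complex valued points of the ring $W_{\rat}(A)\subset 1+tA[[t]]$ of rational Witt vectors underlie two constructions which bring topology into arithmetic. Kucharczyk and Scholze \cite{KS} attach to every field $F\supset\Q(\mu_\infty)$ a compact Hausdorff space $X_F$ with the same finite coverings and the same torsion cohomology as $\spec F$. Deninger \cite{D2} attaches to a scheme $X$ a space $W_{\rat}(X)(\C)$ with commuting Frobenius maps $F_m$, and obtains a flow by suspension. A point of his space is a point $x\in X$ together with a multiplicative map $P$ from an algebraic closure of $\kappa(x)$ to $\C$, taken up to conjugation.

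For the correct version of these spaces, Deninger expects that the finite coverings recover the \'etale fundamental group \cite[Introduction]{D2} and that sheaf cohomology recovers Weil-\'etale cohomology \cite{D4}. He traces the defects of the present version to the fact that $P$ ignores addition. For $p$-adic points the cure is to ask for additivity modulo $p$. A complex counterpart has been missing \cite[\S\,4]{D3}, and \cite{D1} proposes to look for better spaces by requiring more than Galois descent.

We study the condition
\begin{equation}\label{eq:add}
|P(b)|<|P(a)|\quad\Longrightarrow\quad P(a+b)=P(a)\; .
\end{equation}
Together with a boundedness condition it defines, for every quasi-compact and quasi-separated scheme $X$, a compact Hausdorff space $\Dh(X)$. This space is stable under all $F_m$ and contains Deninger's points over the closed points with finite residue field. Prescribing $P$ on the roots of unity singles out a closed subspace $\Th(X)$. The effect of \eqref{eq:add} is that the cohomology of $\Th(X)$ satisfies descent for blow-ups, and hence for the $h$-topology (Proposition \ref{p:descent}).

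Our main result, Theorem \ref{t:main}, extends the theorem of Kucharczyk and Scholze from fields to schemes. For every quasi-compact and quasi-separated scheme $X$ over $\Q(\mu_\infty)$, the finite coverings of $\Th(X)$ are the finite \'etale coverings of $X$, and
\[
H^i(\Th(X),\Z/n)=H^i_{\et}(X,\Z/n)\quad\text{for all } i \text{ and } n\; .
\]
The same holds in positive and mixed characteristic at the primes which are invertible on $X$. Suspending Frobenius maps gives a second functorial compact space $\Yh(X)$, for which no roots of unity are needed. It has the finite coverings and the torsion cohomology of $X$ for every such $\Q$-scheme without formally real residue fields. This last restriction is necessary (Corollary \ref{c:sharp}). The result is new already for fields. It settles the problem of descent along the cyclotomic extension raised in \cite[\S\,1]{KS}, in the sense that it provides a compact model whenever one can exist.

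For a variety $X$ over $\F_q$, $q=p^f$, the suspension of $F_q$ is a flow on a compact Hausdorff space $\Mh(X)$. Its attracting closed orbits correspond bijectively to the closed points $x$, and they have length $\log N(x)$. For proper $X$, the zeta function is the alternating product of the characteristic polynomials of the return map on the $\ell$-adic cohomology of a leaf (Theorem \ref{t:orbits}). For smooth $X$ we prove that the ordinary sheaf cohomology of $\Mh(X)$ is Lichtenbaum's Weil-\'etale cohomology away from $p$ (Theorem \ref{t:weil}):
\[
H^i(\Mh(X),\Z[1/p](w))=H^i_W(X,\Z(w))[1/p]\quad\text{for } w=0,1\; .
\]
Here $\Z[1/p](w)$ is a local system of rank one. For $\spec\Z$, the Kubota--Leopoldt zeta function appears as a characteristic polynomial of Frobenius on the homology of a subspace of $W_{\rat}(\spec\Z)(\C)$ (Corollary \ref{c:iwasawa}).

Several ingredients come from earlier work. The arguments over a single field, namely the acyclicity of spaces of characters and the use of Kummer theory to control stabilizers, are those of \cite{KS}. So is the relation between Frobenius and the cyclotomic action, which is proved there for fields with a pro-$\ell$ Galois group. Condition \eqref{eq:add} is the rule by which numbers of different size are added in Viro's tropical complex hyperfield \cite{Vi}. Jun \cite{J} describes Berkovich spaces by hyperfields in a related way. Our spaces lie over the compact Berkovich spaces of \cite{Th}, somewhat as the spaces of Kato and Nakayama \cite{KN} lie over log schemes. The groups $K^\times/(1+\emm)$ which govern the fibres define the Tate twist in \cite{Sch}. Berkovich's comparison theorems \cite{Be} concern the \'etale site of his spaces, whereas ours concern ordinary topology. The reduction to valuation rings follows \cite{BS} and \cite{BM}. Morin \cite{M} related the Weil-\'etale topos to the conjectural dynamical system, and \cite{D5} contains flows attached to certain elliptic curves over finite fields.

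We do not obtain everything that is hoped for in \cite{D2}. The spaces are still infinite dimensional in general. We say nothing about $p$-torsion coefficients in residue characteristic $p$, nor about the complex zeros of the Riemann zeta function.

\section{Background on compact spaces and the $h$-topology}\label{sec:1}

Rings are commutative and unital. Schemes are quasi-compact and quasi-separated, and compact spaces are Hausdorff. Cohomology of spaces means sheaf cohomology, and complexes are objects of the derived $\infty$-category of abelian groups.

Two standard facts will be used freely. For a map of compact spaces, the stalks of the higher direct images are the cohomology groups of the fibres. For a cofiltered limit of compact spaces, the cohomology and the category of finite coverings are the colimits of those of the terms.

We call a compact space \emph{profinitely trivial} if it is non-empty and connected, all its finite coverings are trivial, and its cohomology with finite constant coefficients vanishes in positive degrees.

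\begin{lemma}\label{l:trivial}
a) If the target and all fibres of a map of compact spaces are profinitely trivial, then so is the source. Products and cofiltered limits of profinitely trivial spaces are profinitely trivial.\\
b) The Pontryagin dual $\hat W$ of a discrete $\Q$-vector space $W$ is profinitely trivial, and $H^j(\hat W,\Q)=\bigwedge^jW$.
\end{lemma}

\begin{proof}
a) For cohomology use the Leray spectral sequence. A trivialization of a finite covering over a fibre extends over the preimage of a neighbourhood. As the fibres are connected, every finite covering therefore comes from the target. The remaining claims follow by passing to limits.\\
b) The space $\hat W$ is the limit of the tori $\hat N$ for the finitely generated subgroups $N\subset W$. The transition map from $\frac1mN$ to $N$ is multiplication by $m$ on a torus. For suitable $m$ it kills a given finite covering, or a given class of positive degree with finite coefficients.
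\end{proof}

For a ring $A$ let $\tA$ be the $A$-algebra generated by symbols $t_{f,1},\ldots,t_{f,\deg f}$ for all monic $f\in A[t]$, subject to the relations $f(t)=\prod_i(t-t_{f,i})$. We call these symbols the universal roots. The profinite group $\Pi_A=\prod_fS_{\deg f}$ acts on $\tA$ with open stabilizers.

\begin{lemma}\label{l:split}
a) Let $\varphi:A\to K$ be a map to an algebraically closed field. Its extensions to $\tA$ form a single $\Pi_A$-orbit, and the image of each is the integral closure of $\varphi(A)$ in $K$. In particular, the residue field of a prime of $\tA$ is an algebraic closure of the residue field of $A$ below it.\\
b) A map $A\to A'$ induces compatible maps $\tA\to\tA'$ and $\Pi_{A'}\to\Pi_A$. If $A$ is a filtered colimit of rings $A_i$, then $\tA=\varinjlim\tA_i$ and $\Pi_A=\varprojlim\Pi_{A_i}$.
\end{lemma}

\begin{proof}
An extension of $\varphi$ is the choice of an ordering of the roots of $\varphi(f)$ for every $f$. Every element which is integral over $\varphi(A)$ is such a root. This gives a). For b), send $t_{f,i}$ to $t_{f',i}$ where $f'$ is the image of $f$, and note that the set of monic polynomials commutes with filtered colimits.
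\end{proof}

An \emph{$h$-cover} is a finitely presented morphism $X'\to X$ along which every map from the spectrum of a valuation ring lifts after extending the valuation ring. Over an affine base, an $h$-cover is refined by an open cover of a proper surjective scheme \cite[\S\,2]{BS}. A presheaf is \emph{finitary} if it turns cofiltered limits of schemes with affine transition maps into colimits. All presheaves of complexes below will have cohomology which is uniformly bounded below.

The following criterion is \cite[Theorem 2.9]{BS}. We combine it with the fact that open covers and finite locally free surjections generate the $fppf$-topology \cite[Tag 05WN]{stacks}.

\begin{theorem}[Bhatt--Scholze]\label{t:BS}
A presheaf of complexes $E$ on the schemes over $S$ is an $h$-sheaf if it has the following properties.\\
i) $E(\emptyset)=0$, and $E$ has Mayer--Vietoris squares for open covers.\\
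ii) $E$ satisfies descent for finite locally free surjections.\\
iii) Let $X'\to X$ be proper and an isomorphism outside a closed subscheme $C\subset X$ with preimage $C'$. Then $E(X)=E(X')\times_{E(C')}E(C)$.
\end{theorem}

By proper base change, $R\Gamma_{\et}(-,M)$ is a finitary $h$-sheaf for every finite abelian group $M$. As in \cite{D1}, a valuation ring is called \emph{aic} if its quotient field is algebraically closed. The next lemma is well known, c.f.\ \cite{BM}.

\begin{lemma}\label{l:points}
a) Every $h$-cover of the spectrum of an aic valuation ring has a section.\\
b) Consider a property of $A$-algebras which passes from $B$ to every $B$-algebra, and which holds for a filtered colimit only if it holds for some term. If it holds for all aic valuation rings over $A$, then it holds for the members of a finite family of algebras forming an $h$-cover of $\spec A$.\\
c) A map of finitary $h$-sheaves of complexes is an isomorphism if it is one on all aic valuation rings.
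\end{lemma}

\begin{proof}
a) A proper surjection has a section by the valuative criterion, and an open cover of a local scheme has a section.\\
b) Choose representatives for the finitely presented $A$-algebras with the property. Assume that no finite set $J$ of them is an $h$-cover. Then for each $J$ there is an aic valuation ring $V_J$ over $A$ which receives no map from a member of $J$. Take an ultrafilter which contains the set $\{J\mid B\in J\}$ for every representative $B$. The ultraproduct of the $V_J$ is an aic valuation ring, so it receives a map from some representative $B$. As $B$ is finitely presented, it maps to $V_J$ for some $J$ containing $B$. This is a contradiction.\\
c) The lowest non-zero cohomology presheaf of the cone would be an $h$-sheaf. By b) all its sections vanish on an $h$-cover.
\end{proof}

\section{The additive part of a rational Witt space}\label{sec:2}

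\begin{defn}
A multiplicative map $P$ from a ring to $\C$ with $P(0)=0$ and $P(1)=1$ is called additive to leading order if it satisfies \eqref{eq:add}.
\end{defn}

If $|P(a+b)|$ exceeded both $|P(a)|$ and $|P(b)|$, then \eqref{eq:add} applied to $a+b$ and $-b$ would give $P(a)=P(a+b)$, which is absurd. Hence $|P|$ is an ultrametric multiplicative seminorm, and its kernel is a prime ideal. By \eqref{eq:add}, the map $P$ factors over the quotient by this ideal. It then extends to the quotient field, where \eqref{eq:add} still holds.

By a \emph{valued field} we mean an algebraically closed field $K$ with a non-archimedean, possibly trivial, real absolute value. Let $K^\circ$ be its valuation ring and $\emm$ the maximal ideal, and set
\[
\RV(K)=K^\times/(1+\emm)\; ,\qquad D(K)=\Hom(\RV(K),S^1)\; .
\]
The maps on $K$ which are additive to leading order and have the given absolute value are exactly the products $P=|\;|\cdot\chi$ with $\chi\in D(K)$. The group $\RV(K)$ is divisible, and its torsion subgroup is the group of roots of unity of $K^\circ/\emm$. Thus $\RV(K)$ is the product of its torsion subgroup with the $\Q$-vector space $W=\RV(K)\otimes\Q$.

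Fix a non-empty set $L$ of prime numbers. An \emph{$L$-number} is a positive integer whose prime factors lie in $L$. Let $\mu_L\subset\C^\times$ be the group of roots of unity whose order is an $L$-number. Set $R_L=\Z[L^{-1},\mu_L]$ and $\Z_{(L)}=\Z[p^{-1}\mid p\notin L]$.

If $K^\circ$ is an $R_L$-algebra, let $T(K)\subset D(K)$ consist of the $\chi$ which satisfy $\chi(\zeta)=\zeta$ for $\zeta\in\mu_L$ and are trivial on the roots of unity of order prime to $L$.

Now assume only that the primes in $L$ are units in $K^\circ$. For $\ell\in L$ put $\ell^*=\ell$ if $\ell$ is odd and $\ell^*=4$ if $\ell=2$, and let $g_\ell=1+\ell^*$. For a primitive $\ell^*$-th root of unity $\zeta\in K$, let $D_{\ell,\zeta}(K)$ consist of the $\chi\in D(K)$ which satisfy $\chi(\zeta)=e^{2\pi i/\ell^*}$ and are trivial on the roots of unity of order prime to $\ell$. Define
\begin{equation}\label{eq:Y}
Y(K)=\prod_{\ell\in L}\prod_\zeta\Big(D_{\ell,\zeta}(K)\times\prod_{p\neq\ell}\Z_p\times\R\Big)\Big/\Z\; ,
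\end{equation}
where $1\in\Z$ acts by $(\chi,y,u)\mapsto(\chi^{g_\ell},y+1,u+1)$. The proof below shows that this action is by homeomorphisms.

\begin{lemma}\label{l:fibres}
a) The spaces $T(K)$ and $Y(K)$ are profinitely trivial.\\
b) Let $K$ be algebraic over a subfield $\kappa$. Let $\Gamma\subset\Aut(K/\kappa)$ be a closed subgroup which preserves the absolute value and fixes a point of $T(K)$ or of $Y(K)$. In the second case assume that $2\notin L$ or that $\kappa$ is not formally real. Then the order of $\Gamma$ is prime to $L$.
\end{lemma}

\begin{proof}
a) The space $T(K)$ is a torsor under $\hat W$. Similarly $D_{\ell,\zeta}(K)$ is the product of $\hat W$ with a torsor under $1+\ell^*\Z_\ell=g_\ell^{\Z_\ell}$. The map $\chi\mapsto\chi^{g_\ell}$ is bijective on both factors. Hence each factor in \eqref{eq:Y} maps with fibres $\hat W$ to the solenoid $(\prod_p\Z_p\times\R)/\Z=\hat\Q$. Now apply Lemma \ref{l:trivial}.

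b) Let $\ell\in L$. Suppose that a non-trivial closed pro-$\ell$ subgroup of $\Gamma$ fixes a character $\chi$ which is non-trivial on $\mu_\ell$. This subgroup fixes $\mu_\ell$ pointwise and has a quotient of order $\ell$. By Kummer theory it contains an element $\sigma$ such that $\sigma(a)/a$ is a primitive $\ell$-th root of unity for some $a\in K^\times$. But $\chi(\sigma(a)/a)=1$, a contradiction. This settles the case of $T(K)$.

In the case of $Y(K)$, an element of $\Gamma$ which fixes $\mu_{\ell^*}$ preserves each factor $(\ell,\zeta)$. Since $\Z$ acts freely on $\R$, it fixes the corresponding character. For odd $\ell$ it follows that an $\ell$-Sylow subgroup of $\Gamma$ is trivial. For $\ell=2$ it has order at most two. By the theorem of Artin and Schreier, an involution in $\Gamma$ would make $\kappa$ formally real.
\end{proof}

In the following, $Z$ stands for one of $D,T,Y$, and $\Zh$ for the corresponding one of $\Dh,\Th,\Yh$. Accordingly, schemes are taken over $\Z$, over $R_L$ or over $\Z[L^{-1}]$.

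\begin{defn}\label{d:points}
Let $\Zh(X)$ be the set of isomorphism classes of triples $\xi=(K,\varphi,z)$. Here $K$ is a valued field, $\varphi:\spec K^\circ\to X$ is a morphism and $z\in Z(K)$. We require that $K$ is algebraic over $\kappa(x)$, where $x$ is the image of the generic point. We call $x$ the support of $\xi$, and the image of the closed point its centre.
\end{defn}

A morphism $X\to X'$ acts by restricting the data to the algebraic closure in $K$ of the new residue field. We write $\Zh(A)$ for $\Zh(\spec A)$. A point of $\Dh(X)$ will also be written as $(K,\varphi,P)$. We set $F_m(K,\varphi,P)=(K,\varphi,P^m)$, where $K$ now carries the absolute value $|P|^m$. For $a\in\Oh(X)$ we set $f_a(\xi)=P(\varphi^*a)$.

Let $\Bh(A)$ be the compact space of ultrametric multiplicative seminorms $v\le1$ on $A$. Let $K_v$ be the quotient field of $A/\ker v$.

\begin{prop}\label{p:top}
The sets $\Zh(X)$ carry compact topologies with the following properties.\\
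a) $\Zh$ is a functor to compact spaces. It commutes with cofiltered limits along affine transition maps. The maps $F_m$ and $f_a$ are continuous, and $\Th(X)$ is closed in $\Dh(X)$.\\
b) For an open subscheme $U\subset X$, the space $\Zh(U)$ is the closed subspace of points with centre in $U$. For a closed subscheme $C\subset X$, the space $\Zh(C)$ is the closed subspace of points with support in $C$.\\
c) Let $V$ be an aic valuation ring. The natural map $\Zh(V)\to\Bh(V)$ is continuous with fibres $Z(K_v)$. Moreover $\Dh(V)$ is the space of maps $P:V\to\C$ with $|P|\le1$ which are additive to leading order, with the topology of pointwise convergence.
\end{prop}

\begin{proof}
First let $X=\spec A$. Let $\tilde\Dh(A)$ be the set of maps $P:\tA\to\C$ with $|P|\le1$ which are additive to leading order. For fixed $a,b$ the set where \eqref{eq:add} fails is open. Hence $\tilde\Dh(A)$ is closed in a product of discs, and so it is compact. It maps to $\Bh(\tA)$ by $P\mapsto|P|$. By Lemma \ref{l:split} the fields $K_v$ are algebraically closed, and the fibre over $v$ is $D(K_v)$.

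Every root of unity in $K_v$ is the image of a universal root of some $t^m-1$. So the conditions defining $T(K_v)$ cut out a closed subspace $\tilde\Th(A)$. In the same way, each universal root $\zeta$ of the $\ell^*$-th cyclotomic polynomial defines a closed subspace with fibres $D_{\ell,\zeta}(K_v)$. On it, composition with the map $c\mapsto c^{g_\ell}|c|^{1-g_\ell}$ of $\C$ is a continuous bijection over $\Bh(\tA)$, hence a homeomorphism. Form the suspensions as in \eqref{eq:Y}, and let $\tilde\Yh(A)$ be their fibre product over $\Bh(\tA)$. This is a compact space with fibres $Y(K_v)$.

In all three cases $\Pi_A$ acts continuously on $\tilde\Zh(A)$, and by Lemma \ref{l:split} a) the set of orbits is $\Zh(A)$. We give it the quotient topology, which is compact. Functoriality follows from Lemma \ref{l:split} b).

For a filtered colimit $A=\varinjlim A_i$ we have $\tilde\Zh(A)=\varprojlim\tilde\Zh(A_i)$ and $\Pi_A=\varprojlim\Pi_{A_i}$. Cofiltered limits of non-empty compact spaces are non-empty. Applied to orbits and to transporters, this gives $\Zh(A)=\varprojlim\Zh(A_i)$.

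The assertions in b) are clear on the level of sets for all $X$. In particular they hold topologically for affine schemes, by compactness. For general $X$ choose a finite affine open cover $\{U_i\}$, and give $\Zh(X)$ the quotient topology from $\coprod\Zh(U_i)$. Each $U_i\cap U_j$ is a finite union of affine schemes, so the equivalence relation is closed and $\Zh(X)$ is compact.

For any morphism $\spec B\to X$, the space $\Zh(B)$ is a finite union of closed subspaces $\Zh(B[b^{-1}])$ such that $\spec B[b^{-1}]$ maps to some $U_i$. Hence $\Zh(B)\to\Zh(X)$ is continuous. So the topology is functorial and independent of the cover, and a) and b) reduce to the affine case.

For c) choose a $V$-algebra map $\tilde V\to V$. Pulling back along it gives continuous bijections from the compact spaces in the statement onto the fibres of $\Zh(V)$, respectively onto $\Dh(V)$.
\end{proof}

We have $W_{\rat}(K)=\Z[K^\times]$ for algebraically closed $K$, c.f.\ \cite[\S\,1]{D1}. So a point $(K,\varphi,P)$ of $\Dh(A)$ gives a ring homomorphism $W_{\rat}(A)\to W_{\rat}(K)\to\C$.

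\begin{prop}\label{p:witt}
This identifies $\Dh(A)$ with a compact subspace of the space $\Hom(W_{\rat}(A),\C)$ with the topology of pointwise convergence.
\end{prop}

\begin{proof}
The value on $1+a_1t+\ldots+a_dt^d$ is $\sum_iP(t_{f,i})$, where $f=t^d+a_1t^{d-1}+\ldots+a_d$. So the map is continuous, and it remains to prove injectivity.

Let $J$ be a finite set of monic polynomials and $\Pi_J=\prod_{f\in J}S_{\deg f}$. Let $A_J\subset\tA$ be the $A$-algebra generated by their universal roots. For $c\in A_J$ the polynomial $\prod_{\sigma\in\Pi_J}(1-\sigma(c)t)$ comes from $A[t]$, by the theorem on symmetric polynomials. If $P,P'\in\tilde\Dh(A)$ give the same homomorphism, we therefore have $\sum_\sigma P\circ\sigma=\sum_\sigma P'\circ\sigma$ on $A_J$. Distinct characters of a monoid are linearly independent, so $P'=P\circ\sigma$ on $A_J$ for some $\sigma$. As $\Pi_A$ is compact, one element $\sigma\in\Pi_A$ works for all $J$.
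\end{proof}

Thus $\Dh(A)$ consists of those points of Deninger's space which satisfy \eqref{eq:add} and are bounded by $1$ on $A$, and $F_m$ is induced by the Witt vector Frobenius. For a field, boundedness forces the absolute value to be trivial, and \eqref{eq:add} is automatic. If $L$ is the set of all primes and $F\supset\Q(\mu_\infty)$, then $\Th(F)$ is therefore the space $X_F$ of \cite{KS}.

\section{Descent and comparison with the \'etale topology}\label{sec:3}

In this section $\Zh$ is either $\Th$ or $\Yh$. For $\Zh=\Th$ we call every $R_L$-scheme \emph{admissible}. For $\Zh=\Yh$ we call a $\Z[L^{-1}]$-scheme admissible if $2\notin L$ or if none of its residue fields is formally real. Schemes over an admissible scheme are admissible. By Lemma \ref{l:fibres} b), the automorphism group $\Gamma_\xi$ of a triple $\xi$ on an admissible scheme has order prime to $L$.

Let $X'\to X$ be finite and let $\xi=(K,\varphi,z)\in\Zh(X)$. Write $\Omega_\xi$ for the finite set of lifts of $\varphi$ to $X'$. It is non-empty if $X'\to X$ is surjective, and its formation commutes with fibre products over $X$. The residue fields of $X'$ are algebraic over those of $X$. So Definition \ref{d:points} shows that
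\begin{equation}\label{eq:fibre}
\text{the fibre of }\;\Zh(X')\longrightarrow\Zh(X)\;\text{ over }\xi\text{ is }\;\Omega_\xi/\Gamma_\xi\; .
\end{equation}

\begin{prop}\label{p:descent}
Let $S$ be admissible and let $\Gh$ be a sheaf of $\Z_{(L)}$-modules on $\Zh(S)$. Then $X\mapsto R\Gamma(\Zh(X),\Gh)$ is a finitary $h$-sheaf on the schemes over $S$.
\end{prop}

\begin{proof}
The presheaf is finitary by Proposition \ref{p:top} a). We check the conditions of Theorem \ref{t:BS}.

i) By Proposition \ref{p:top} b), an open cover $X=U\cup U'$ gives a cover of $\Zh(X)$ by the closed subspaces $\Zh(U)$ and $\Zh(U')$. Their intersection is $\Zh(U\cap U')$. Now use the Mayer--Vietoris sequence for closed covers.

ii) Let $X'_\bullet$ be the \v{C}ech nerve of a finite locally free surjection $X'\to X$. The maps $q_k:\Zh(X'_k)\to\Zh(X)$ have finite fibres, so they have no higher direct images. By \eqref{eq:fibre}, the stalk at $\xi$ of the complex $\Gh\to q_{0*}\Gh\to q_{1*}\Gh\to\ldots$ is the complex of $\Gamma_\xi$-invariants of
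\[
0\longrightarrow\Gh_\xi\longrightarrow\Map(\Omega_\xi,\Gh_\xi)\longrightarrow\Map(\Omega_\xi^2,\Gh_\xi)\longrightarrow\ldots
\]
This complex is exact because $\Omega_\xi\neq\emptyset$. The group $\Gamma_\xi$ acts through a finite quotient whose order is invertible in $\Z_{(L)}$, so taking invariants preserves exactness. Hence the $q_{k*}\Gh$ form a resolution of $\Gh$, which gives descent.

iii) Let $X'\to X$ be proper and an isomorphism outside $C$. The preimage of $\Zh(C)$ in $\Zh(X')$ is $\Zh(C')$. If the support of $(K,\varphi,z)$ is not in $C$, then $\varphi$ lifts uniquely to $X'$ by the valuative criterion, and the residue field of the support does not change. Hence
\[
\Zh(X')\setminus\Zh(C')\longrightarrow\Zh(X)\setminus\Zh(C)
\]
is a proper bijection, that is, a homeomorphism. The two compact pairs therefore have the same relative cohomology.
\end{proof}

An aic valuation ring $V$ is the filtered union of its intersections with the algebraically closed subfields of finite transcendence degree in its quotient field. These intersections are aic valuation rings of finite rank.

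Suppose that $V$ has finite rank $r$, with primes $0=\ep_0\subset\ldots\subset\ep_r$ and residue fields $\kappa_0,\ldots,\kappa_r$. For $i<r$ choose an absolute value $|\;|_i$ on $\kappa_i$ with valuation ring $(V/\ep_i)_{\ep_{i+1}}$. Its residue field is $\kappa_{i+1}$.

A point of $\Bh(V)$ with kernel $\ep_i$ is an absolute value on $\kappa_i$ whose valuation ring contains $V/\ep_i$. So it is trivial or a positive power of $|\;|_i$. Choosing $a_i\in\ep_{i+1}\setminus\ep_i$ we obtain a continuous bijection, hence a homeomorphism,
\begin{equation}\label{eq:interval}
\Bh(V)\longrightarrow[0,r]\; ,\qquad v\longmapsto\sum_{i<r}v(a_i)\; .
\end{equation}

\begin{lemma}\label{l:val}
For an aic valuation ring $V$, the space $\Zh(V)$ is profinitely trivial.
\end{lemma}

\begin{proof}
By Proposition \ref{p:top} a) and Lemma \ref{l:trivial} we may assume that $V$ has finite rank. Then $\Zh(V)$ maps to the interval \eqref{eq:interval} with profinitely trivial fibres, by Proposition \ref{p:top} c) and Lemma \ref{l:fibres} a).
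\end{proof}

\begin{theorem}\label{t:main}
Let $\Zh$ be $\Th$ or $\Yh$, and let $X$ be an admissible scheme.\\
a) For every finite abelian group $M$ whose order is an $L$-number there is an isomorphism
\[
R\Gamma_{\et}(X,M)\xrightarrow{\;\sim\;}R\Gamma(\Zh(X),M)\; .
\]
It is natural in $X$ and $M$, and compatible with cup products.\\
b) Let $G$ be a finite group whose order is an $L$-number. Then $X'\mapsto\Zh(X')$ is an equivalence from the groupoid of \'etale $G$-torsors over $X$ to the groupoid of principal $G$-bundles over $\Zh(X)$.
\end{theorem}

\begin{proof}
a) The left hand side is the \'etale sheafification of the constant presheaf $M$. By Proposition \ref{p:descent} the right hand side is an \'etale sheaf. So the inclusion of the constants extends uniquely to a natural map between them. For $M=\Z/n$ this can be done with sheaves of $E_\infty$-rings, which gives the compatibility with products. Both sides are finitary $h$-sheaves. On an aic valuation ring both are equal to $M$, by Lemma \ref{l:val}. Now apply Lemma \ref{l:points} c).

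In degree zero we learn that $X$ and $\Zh(X)$ have the same open and closed subsets, hence the same locally constant functions with values in a finite set.

b) For a $G$-torsor $X'$, the group $\Gamma_\xi$ acts on $\Omega_\xi$ through a homomorphism to $G$. This homomorphism is trivial because the orders are coprime. By \eqref{eq:fibre}, the group $G$ acts freely on $\Zh(X')$ with quotient $\Zh(X)$. So $\Zh(X')$ is a principal bundle. Its formation commutes with base change and with products of torsors.

The graph of an isomorphism $\Zh(X_1)\to\Zh(X_2)$ of bundles is an open and closed subset of $\Zh(X_1\times_XX_2)$. It comes from a unique open and closed subscheme of $X_1\times_XX_2$. Every point of $X$ is the support of some triple with trivial absolute value. Looking at the fibres over these triples, we see that the subscheme is the graph of an isomorphism of torsors. Thus the functor is fully faithful.

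Now let $Q$ be a principal $G$-bundle over $\Zh(X)$. By Lemmas \ref{l:val} and \ref{l:points} b) there is an $h$-cover $X'\to X$ such that $Q$ is trivial over $\Zh(X')$. A trivialization gives a locally constant cocycle $\Zh(X'\times_XX')\to G$, and hence a cocycle on $X'\times_XX'$. Finite \'etale covers descend along open covers and along finitely presented proper surjections \cite[IX, 4.12]{SGA1}, hence along $h$-covers. So the cocycle defines a $G$-torsor $X_1$ over $X$.

Let $I$ be the finite covering of $\Zh(X)$ formed by the fibrewise isomorphisms from $\Zh(X_1)$ to $Q$. By construction, $I$ has a section over $\Zh(X')$ whose two pullbacks to $\Zh(X'\times_XX')$ agree. Apply Proposition \ref{p:descent} to the sheaf $\Z_{(L)}[I]$. It shows that the section descends to a section of $\Z_{(L)}[I]$ over $\Zh(X)$. The map $\Zh(X')\to\Zh(X)$ is surjective by Lemma \ref{l:points} a), so the descended section lies in $I$. Hence $Q\cong\Zh(X_1)$.
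\end{proof}

\begin{cor}\label{c:sharp}
Let $L$ be the set of all primes and let $X$ be a $\Q$-scheme.\\
a) If no residue field of $X$ is formally real, then the finite \'etale coverings of $X$ are equivalent to the finite coverings of $\Yh(X)$. Corresponding finite local systems have the same cohomology. If $X$ is a $\Q(\mu_\infty)$-scheme, the same holds for $\Th(X)$.\\
b) If some residue field of $X$ is formally real, then $H^*_{\et}(X,\Z/2)$ is not isomorphic as a graded ring to the cohomology of any compact space.
\end{cor}

\begin{proof}
a) Coverings of degree $d$ correspond to torsors under $S_d$, and morphisms are given by their graphs as above. For a local system choose a $G$-torsor $X'$ on which it becomes a constant $G$-module $M$. Then apply $R\Gamma(G,-)$ to Theorem \ref{t:main} a) for $X'$ and $M$.\\
b) The class of $-1$ in $H^1_{\et}(X,\Z/2)$ is not nilpotent, as one sees over a real closed field. On a compact space every class of positive degree comes from a finite polyhedron, and is therefore nilpotent.
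\end{proof}

\section{Frobenius and the cyclotomic action}\label{sec:4}

Let $X_0$ be a $\Z[L^{-1}]$-scheme and $X=X_0\otimes R_L$. A map $P$ which is injective on $\mu_L(K)$ determines a unique homomorphism $e:R_L\to K^\circ$ with $P(e(\zeta))=\zeta$ for all $\zeta\in\mu_L$. Hence $\Th(X)\to\Dh(X_0)$ is a closed embedding. Its image consists of the points for which $P$ is injective on $\mu_L(K)$ and trivial on the roots of unity of order prime to $L$.

For $m$ prime to $L$, the map $F_m$ restricts to a homeomorphism of $\Th(X)$. Indeed, the quotient of $\RV(K)$ by its torsion of order prime to $L$ is uniquely $m$-divisible. Let $\sigma_m$ be the automorphism of $R_L$ with $\sigma_m(\zeta)=\zeta^m$. It acts on the \'etale cohomology of $X$. The following result extends \cite[Theorem 1.11]{KS}, which treats fields with a pro-$\ell$ Galois group.

\begin{prop}\label{p:frob}
Let $n$ be an $L$-number and let $m$ be prime to $L$. Under the isomorphism $H^i(\Th(X),\Z/n)=H^i_{\et}(X,\Z/n)$, the map $F_m^*$ corresponds to $\sigma_m^{-1}$.
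\end{prop}

\begin{proof}
For any $R_L$-scheme $X$, let $X^{(m)}$ be the same scheme with the structure map composed with $\sigma_m^{-1}$. Then $P\mapsto P^m$ is a natural map $\Th(X)\to\Th(X^{(m)})$. The comparison map is characterized by its restriction to the constants. Therefore this natural map induces the identity of $R\Gamma_{\et}(X,\Z/n)$. For $X=X_0\otimes R_L$, the automorphism $1\otimes\sigma_m^{-1}$ defines an $R_L$-isomorphism $X^{(m)}\to X$ over $X_0$. The composition $\Th(X)\to\Th(X^{(m)})\to\Th(X)$ is $F_m$.
\end{proof}

Now let $L=\{\ell\}$ with $\ell$ odd, and consider the compact connected subspace
\[
\Th_\ell=\Th(\Z[1/\ell,\mu_{\ell^\infty}])\quad\text{of}\quad W_{\rat}(\spec\Z)(\C)\; .
\]
Let $H$ be the Pontryagin dual of $H^1(\Th_\ell,\Q_\ell/\Z_\ell)$, which is the first homology of $\Th_\ell$ with $\Z_\ell$-coefficients. By Proposition \ref{p:frob}, the action of the $F_m$ on $H$ extends to a continuous action of $\Z_\ell^\times$. Let $\omega$ be the Teichm\"uller character, and let $H^{(i)}$ be the $\omega^i$-eigenspace of $\mu_{\ell-1}\subset\Z_\ell^\times$.

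\begin{cor}\label{c:iwasawa}
Let $i$ be even and not divisible by $\ell-1$, and let $g=1+\ell$. Then $H^{(i)}\otimes\Q$ is finite dimensional over $\Q_\ell$. There is a unit $U\in\Z_\ell[[t]]^\times$ such that the Kubota--Leopoldt function satisfies
\[
L_\ell(1-s,\omega^i)=U(g^s-1)\,\det\big(g^s-F_g\mid H^{(i)}\otimes\Q\big)\quad\text{for } s\in\Z_\ell\; .
\]
\end{cor}

\begin{proof}
By Theorem \ref{t:main}, the group $H$ is the Galois group of the maximal abelian pro-$\ell$ extension of $\Q(\mu_{\ell^\infty})$ which is unramified outside $\ell$. By Proposition \ref{p:frob}, the map $F_m$ acts on it as conjugation by $\sigma_m$. For this module, the assertion is the theorem of Mazur and Wiles \cite{MW} together with the vanishing of the $\mu$-invariant \cite{FW}.
\end{proof}

\section{Finite fields and Weil-\'etale cohomology}\label{sec:5}

Let $q$ be a power of $p$, and let $L$ be the set of primes different from $p$. Fix an injective character $\iota:\oF_q^\times\to\C^\times$. It makes $\oF_q$ into an $R_L$-algebra.

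For an $\F_q$-scheme $X$ put $\oX=X\otimes\oF_q$ and $\phi=\Fr_X\times\mathrm{id}$, where $\Fr_X$ is the $q$-Frobenius. As in section \ref{sec:4}, the space $\Th(\oX)$ embeds into $\Dh(X)$. Its image consists of the points for which $P\circ e=\iota$ on $\oF_q^\times$ for some $\F_q$-embedding $e:\oF_q\to K$. The $q$-th power map of $K$ gives an isomorphism between $(K,\Fr_X\circ\varphi,P)$ and $(K,\varphi,P^q)$. Hence $\Th(\phi)$ is the restriction of $F_q$, and it is a homeomorphism.

We form Deninger's suspension with this one Frobenius:
\[
\Mh(X)=\big(\Th(\oX)\times\R\big)\big/\big((F_q\xi,u)\sim(\xi,u+\log q)\big)\; .
\]
This is a compact space on which $\R$ acts by translation. Its closed orbits correspond to the periodic orbits of $F_q$. A point $\xi$ of period $k$ is \emph{attracting} if all points in a neighbourhood of $\xi$ converge to $\xi$ under the iterates of $F_q^k$. In this case we call the corresponding closed orbit attracting.

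\begin{theorem}\label{t:orbits}
Let $X$ be of finite type over $\F_q$.\\
a) The attracting closed orbits $\gamma$ of $\Mh(X)$ correspond bijectively to the closed points $x$ of $X$, and the length of $\gamma$ is $l(\gamma)=\log N(x)$.\\
b) For $\ell\neq p$ set $H^i_\ell=(\varprojlim H^i(\Th(\oX),\Z/\ell^r))\otimes\Q$. If $X$ is proper, then
\[
\zeta(X,s)=\prod_{\gamma\ \mathrm{attracting}}\big(1-e^{-s\,l(\gamma)}\big)^{-1}=\prod_i\det\big(1-q^{-s}F_q^*\mid H^i_\ell\big)^{(-1)^{i+1}}\; .
\]
\end{theorem}

\begin{proof}
a) The field $\oF_q$ has only the trivial absolute value, and $T(\oF_q)=\{\iota\}$. So each closed point $x$ of $\oX$ is the support of exactly one point $\xi$. This gives a $\phi$-equivariant inclusion $X(\oF_q)\subset\Th(\oX)$. We have to show that its image is the set of attracting periodic points.

Let such an $x$ have period $k$. The points with centre $x$ form an open set, since the complement is the compact space $\Th(\oX\setminus\{x\})$. Choose an affine open $\spec A\subset X$ containing the image of $x$, and generators $a_1,\ldots,a_r\in A\otimes\F_{q^k}$ of the ideal of $x$. Then $\phi^{k*}a_i=a_i^{q^k}$. For a point $\xi'$ with centre $x$ we have $|f_{a_i}(\xi')|<1$, and hence
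\[
f_{a_i}(F_q^{kj}\xi')=f_{a_i}(\xi')^{q^{kj}}\longrightarrow0\quad\text{for } j\to\infty\; .
\]
The iterates stay in the compact space $\Th(A\otimes\oF_q)$, in which $\xi$ is the only common zero of the $f_{a_i}$. So they converge to $\xi$.

Conversely let $\xi=(K,\varphi,P)$ have period $k$, and assume that the image $x_0\in X$ of its support is not closed. We have $P^{q^k}=P$ on $\kappa(x_0)$, so the absolute value is trivial. Choose a function $a$ near $x_0$ whose value is transcendental over $\F_q$, and a homomorphism $\lambda:K^\times\to\Q$ with $\lambda(a)=1$. The characters $P\cdot e^{2\pi iu\lambda}$ for $u\in\R$ define a path $\xi_u$ in $\Th(\oX)$ with $\xi_0=\xi$. We have
\[
f_a(F_q^{kj}\xi_u)=P(a)\,e^{2\pi iuq^{kj}}\; .
\]
For irrational $u$ this does not converge to $P(a)$. So $\xi$ is not attracting.

b) The first equality follows from a). By Theorem \ref{t:main} and the identity $F_q=\Th(\phi)$, the second one is Grothendieck's determinant formula.
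\end{proof}

For an \'etale sheaf $G$, Lichtenbaum's Weil-\'etale cohomology $H^i_W(X,G)$ is the cohomology of the fibre of $1-\sigma$ on $R\Gamma_{\et}(\oX,G)$, where $\sigma$ is the arithmetic Frobenius \cite[\S\,2]{Li}. One sets $\Z(0)=\Z$ and $\Z(1)=\Gm[-1]$.

On $\Mh(X)$ let $\Z[1/p](w)$ be the pullback of the rank one local system on the circle $\R/(\log q)\Z$ with monodromy $q^w$. We orient the circle so that $R\Gamma(\Mh(X),\Z[1/p](w))$ is the fibre of $F_q^*-q^w$ on $R\Gamma(\Th(\oX),\Z[1/p])$.

\begin{theorem}\label{t:weil}
Let $X$ be smooth of finite type over $\F_q$. For $w=0,1$ and all $i$ there are natural isomorphisms
\[
H^i(\Mh(X),\Z[1/p](w))\cong H^i_W(X,\Z(w))\otimes\Z[1/p]\; .
\]
\end{theorem}

The proof needs two lemmas. Put $G_0=\Z[1/p]$ and $G_1=\Gm\otimes\Z[1/p]$.

\begin{lemma}\label{l:smooth}
For $X$ smooth of finite type over $\oF_q$ and $w=0,1$, the natural map $R\Gamma_{\et}(X,G_w)\to R\Gamma_h(X,G_w)$ is an isomorphism.
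\end{lemma}

\begin{proof}
Modulo $n$ with $p\nmid n$, this follows from the Kummer sequence and $h$-descent for finite coefficients. So we may tensor with $\Q$. Then the \'etale and the Zariski cohomology of $G_w$ on $X$ agree.

By \cite[Theorems 14.3.4 and 16.1.4]{CD}, rational motivic cohomology in weight $w$ extends to a presheaf of complexes on all schemes of finite type over $\oF_q$ which satisfies descent for $h$-hypercovers. Let $E$ be its shift by $[w]$. On smooth schemes we have $E=R\Gamma_{\mathrm{Zar}}(-,G_w\otimes\Q)$, by \cite[Theorem 4.1]{MVW}.

By de Jong's theorem \cite{dJ}, every scheme of finite type has an $h$-cover by a smooth scheme. Hence $E$ has no cohomology in negative degrees, and its cohomology in positive degrees vanishes $h$-locally. There is a natural map $G_w\otimes\Q\to H^0E$ on all schemes. For $w=1$ it pulls back the tautological class on $\Gm$. This map is bijective on smooth schemes, so it is an isomorphism $h$-locally. Thus $E=R\Gamma_h(-,G_w\otimes\Q)$.
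\end{proof}

Let $V$ be an aic valuation ring over $\F_q$, and put $\oV=V\otimes\oF_q$. Let $\Sigma$ be the profinite set of $\F_q$-embeddings $\oF_q\to V$. Then $\oV$ is the ring of locally constant functions $\Sigma\to V$. Let $C$ be the ring of locally constant functions $\Sigma\to\Q$.

\begin{lemma}\label{l:weights}
Let $V$ have finite rank.\\
a) We have $H^0(\Th(\oV),\Q)=C$. Sending a unit $a$ to the class of the map $f_a:\Th(\oV)\to S^1$ gives an isomorphism $\oV^\times\otimes\Q\cong H^1(\Th(\oV),\Q)$.\\
b) The automorphism $q^{-j}F_q^*$ of $H^j(\Th(\oV),\Q)$ has finite orbits.
\end{lemma}

\begin{proof}
Let $\mu$ be the group of roots of unity of $V$. Via $e\mapsto\iota\circ e^{-1}$ we view $\Sigma$ as a set of characters of $\mu$. For a divisible group $N$ with torsion subgroup $\mu$, let $\Xi(N)$ be the space of unitary characters of $N$ whose restriction to $\mu$ lies in $\Sigma$. It is the product of $\Sigma$ with the dual of $N_\Q=N\otimes\Q$. By Lemma \ref{l:trivial} we have
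\[
H^j(\Xi(N),\Q)=C\otimes{\textstyle\bigwedge^j}N_\Q\; ,
\]
naturally in $N$. Here $a\in N$ corresponds to the class of $\chi\mapsto\chi(a)$. The map $\chi\mapsto\chi^q$ acts as $\tau\otimes q^j$, where $\tau$ has finite orbits on $C$.

We use the notation introduced before \eqref{eq:interval}, and put $\RV_i=\RV(\kappa_i,|\;|_i)$. There are a surjection $\kappa_i^\times\to\RV_i$ and an inclusion $\kappa_{i+1}^\times\subset\RV_i$. By Proposition \ref{p:top} c), the space $\Th(\oV)\subset\Dh(V)$ consists of the spaces $\Xi(\kappa_i^\times)$, which come from trivial absolute values, and of the points $|\;|_i^u\cdot\chi$ with $0<u<\infty$ and $\chi\in\Xi(\RV_i)$.

For $u\to0$ such a point converges to the pullback of $\chi$ to $\kappa_i^\times$. For $u\to\infty$ it converges to the restriction of $\chi$ to $\kappa_{i+1}^\times$. These limits are uniform in $\chi$ on each element of $V$. We get a continuous bijection, hence a homeomorphism, from the chain of double mapping cylinders of
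\[
\Xi(\kappa_0^\times)\longleftarrow\Xi(\RV_0)\longrightarrow\Xi(\kappa_1^\times)\longleftarrow\ldots\longrightarrow\Xi(\kappa_r^\times)
\]
onto $\Th(\oV)$. The corresponding Mayer--Vietoris sequence contains the maps
\[
H^j(\Th(\oV),\Q)\longrightarrow C\otimes\bigoplus_{i\le r}{\textstyle\bigwedge^j}(\kappa_i^\times)_\Q\longrightarrow C\otimes\bigoplus_{i<r}{\textstyle\bigwedge^j}(\RV_i)_\Q\; .
\]
The second map is onto, as one sees by descending induction on $i$ using the surjections $\kappa_i^\times\to\RV_i$. So the first map identifies $H^j(\Th(\oV),\Q)$ with the kernel of the second. The first map is the restriction to the subspaces $\Xi(\kappa_i^\times)$, on which $F_q$ is $\chi\mapsto\chi^q$. This proves b).

For $j=0$ the kernel is $C$. For $j=1$, consider the families $(a_i)\in\prod\kappa_i^\times$ such that $a_i$ and $a_{i+1}$ have the same image in $\RV_i$ for all $i<r$. These are exactly the families of residues of a unit $a_0\in V^\times$. Hence the kernel is $C\otimes V^\times_\Q=\oV^\times\otimes\Q$, which proves a).
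\end{proof}

\begin{proof}[Proof of Theorem \ref{t:weil}]
By Proposition \ref{p:descent}, the presheaf $E=R\Gamma(\Th(-),\Z[1/p])$ is a finitary $h$-sheaf on $\oF_q$-schemes. The inclusion of the constants gives a map $G_0\to E$. A unit $a$ gives a continuous map $f_a$ to $S^1$. Together with the exponential sequence for sheaves of continuous functions, this gives a map $G_1[-1]\to E$. Sheafifying we obtain
\[
\alpha_w:R\Gamma_h(-,G_w)[-w]\longrightarrow E\quad\text{for } w=0,1\; .
\]

Let $n$ be prime to $p$. Modulo $n$, the map $\alpha_0$ is the isomorphism of Theorem \ref{t:main}. By the Kummer sequence, the source of $\alpha_1$ modulo $n$ is $R\Gamma_h(-,\mu_n)$. On the constants $\mu_n$, the map $\alpha_1$ modulo $n$ is the isomorphism $\mu_n\cong\Z/n$ given, up to sign, by $\iota$ and the exponential function. So $\alpha_1$ is an isomorphism modulo $n$ as well. Hence the cones of $\alpha_0$ and $\alpha_1$ are complexes of $\Q$-vector spaces.

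For an arbitrary $\F_q$-scheme $X$ let $E_w(X)$ be the cone of $\alpha_w$ evaluated on $\oX$. This is a finitary $h$-sheaf in $X$, with a natural endomorphism $\phi^*$. We claim that $\phi^*-q^w$ is an automorphism of $E_w$. By Lemma \ref{l:points} c) it suffices to check this on aic valuation rings $V$, and we may assume that $V$ has finite rank.

The ring $\oV$ is a filtered colimit of finite products of copies of $V$. So Lemma \ref{l:points} a) gives $R\Gamma_h(\oV,G_w)=G_w(\oV)$. By Lemma \ref{l:weights} a), the map $\alpha_w\otimes\Q$ identifies this group, tensored with $\Q$, with $H^w(\Th(\oV),\Q)$. Thus the cohomology of $E_w(V)$ consists of the groups $H^j(\Th(\oV),\Q)$ with $j\neq w$. By Lemma \ref{l:weights} b), each of them is a union of finite dimensional $\phi^*$-stable subspaces on which all eigenvalues have absolute value $q^j\neq q^w$. This proves the claim.

It follows that $R\Gamma(\Mh(X),\Z[1/p](w))$ is the fibre of $\phi^*-q^w$ on $R\Gamma_h(\oX,G_w)[-w]$. For smooth $X$ we may replace $h$-cohomology by \'etale cohomology, by Lemma \ref{l:smooth}. The composition of $\phi$ with the arithmetic Frobenius is the $q$-Frobenius of the scheme $\oX$. It acts on $R\Gamma_{\et}(\oX,G_w)$ as multiplication by $q^w$. Hence $\phi^*$ is invertible and $\phi^*-q^w=\phi^*(1-\sigma)$. So the fibre is Weil-\'etale cohomology.
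\end{proof}

\begin{cor}\label{c:value}
Let $X$ be smooth, projective and geometrically connected over $\F_q$, and write $\zeta(X,s)=Z(X,q^{-s})$. Put $H^i=H^i(\Mh(X),\Z[1/p])$. Then $H^0\cong H^1\cong\Z[1/p]$. The groups $H^i$ for $i\ge2$ are finite and almost all zero. Up to a sign and a power of $p$ we have
\[
\lim_{t\to1}\,(1-t)Z(X,t)=\prod_{i\ge2}|H^i|^{(-1)^i}\; .
\]
\end{cor}

\begin{proof}
Lichtenbaum proves the corresponding statements for the groups $H^i_W(X,\Z)$, with $\Z$ in place of $\Z[1/p]$ and without the power of $p$, in \cite[\S\S\,3 and 8]{Li}. Now apply Theorem \ref{t:weil}.
\end{proof}

\begin{exmp}
Let $X$ be a smooth, projective, geometrically connected curve. The \'etale cohomology of $\Gm$ on $\oX$ consists of $\oF_q^\times$ and $\Pic\,\oX$. By Lang's theorem and Theorem \ref{t:weil}, the cohomology of $\Mh(X)$ with coefficients in $\Z[1/p](1)$ is
\[
H^1=\F_q^\times\; ,\qquad H^2=\Pic(X)\otimes\Z[1/p]\; ,\qquad H^3=\Z[1/p]\; ,
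\]
and it vanishes in all other degrees. So the units, the class group and a fundamental class in degree three all appear in the sheaf cohomology of the flow.
\end{exmp}

\begin{rems}
1) Smoothness was used only in Lemma \ref{l:smooth}. For an arbitrary $\F_q$-scheme, the proof identifies the cohomology of $\Mh(X)$ with the variant of Weil-\'etale cohomology that is formed with the $h$-topology on $\oX$.\\
2) For $w\ge2$, the proof of Lemma \ref{l:weights} produces exterior powers of multiplicative groups where motivic cohomology would require Milnor $K$-groups. Condition \eqref{eq:add} is empty for trivial absolute values, so it does not impose the Steinberg relation asked for in \cite[\S\,1]{KS}. We make no claim for these weights.
\end{rems}

\begin{thebibliography}{MVW06}

\bibitem[Ber93]{Be}
V.~G. Berkovich.
\newblock \'Etale cohomology for non-Archimedean analytic spaces.
\newblock {\em Publ. Math. IH\'ES}, 78:5--161, 1993.

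\bibitem[BM21]{BM}
B.~Bhatt and A.~Mathew.
\newblock The arc-topology.
\newblock {\em Duke Math. J.}, 170(9):1899--1988, 2021.

\bibitem[BS17]{BS}
B.~Bhatt and P.~Scholze.
\newblock Projectivity of the Witt vector affine Grassmannian.
\newblock {\em Invent. Math.}, 209(2):329--423, 2017.

\bibitem[CD19]{CD}
D.-C. Cisinski and F.~D\'eglise.
\newblock {\em Triangulated categories of mixed motives}.
\newblock Springer Monographs in Mathematics, 2019.

\bibitem[dJ96]{dJ}
A.~J. de~Jong.
\newblock Smoothness, semi-stability and alterations.
\newblock {\em Publ. Math. IH\'ES}, 83:51--93, 1996.

\bibitem[Den02]{D5}
C.~Deninger.
\newblock Number theory and dynamical systems on foliated spaces.
\newblock arXiv:math/0204110.

\bibitem[Den06]{D4}
C.~Deninger.
\newblock A dynamical systems analogue of Lichtenbaum's conjectures on special values of Hasse--Weil zeta functions.
\newblock arXiv:math/0605724.

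\bibitem[Den18]{D2}
C.~Deninger.
\newblock Dynamical systems for arithmetic schemes.
\newblock arXiv:1807.06400.

\bibitem[Den23]{D3}
C.~Deninger.
\newblock Primes, knots and periodic orbits.
\newblock arXiv:2301.11643.

\bibitem[Den25]{D1}
C.~Deninger.
\newblock Rational Witt vectors and associated sheaves.
\newblock arXiv preprint, August 2025.

\bibitem[FW79]{FW}
B.~Ferrero and L.~C. Washington.
\newblock The Iwasawa invariant $\mu_p$ vanishes for abelian number fields.
\newblock {\em Ann. of Math. (2)}, 109(2):377--395, 1979.

\bibitem[Jun21]{J}
J.~Jun.
\newblock Geometry of hyperfields.
\newblock {\em J. Algebra}, 569:220--257, 2021.

\bibitem[KN99]{KN}
K.~Kato and C.~Nakayama.
\newblock Log Betti cohomology, log \'etale cohomology, and log de Rham cohomology of log schemes over $\mathbf{C}$.
\newblock {\em Kodai Math. J.}, 22(2):161--186, 1999.

\bibitem[KS16]{KS}
R.~A. Kucharczyk and P.~Scholze.
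\newblock Topological realisations of absolute Galois groups.
\newblock arXiv:1609.04717.

\bibitem[Lic05]{Li}
S.~Lichtenbaum.
\newblock The Weil-\'etale topology on schemes over finite fields.
\newblock {\em Compos. Math.}, 141(3):689--702, 2005.

\bibitem[Mor10]{M}
B.~Morin.
\newblock Sur l'analogie entre le syst\`eme dynamique de Deninger et le topos Weil-\'etale.
\newblock arXiv:1006.0527.

\bibitem[MVW06]{MVW}
C.~Mazza, V.~Voevodsky, and C.~Weibel.
\newblock {\em Lecture notes on motivic cohomology}.
\newblock Clay Mathematics Monographs 2, 2006.

\bibitem[MW84]{MW}
B.~Mazur and A.~Wiles.
\newblock Class fields of abelian extensions of $\mathbf{Q}$.
\newblock {\em Invent. Math.}, 76(2):179--330, 1984.

\bibitem[Sch24]{Sch}
P.~Scholze.
\newblock Berkovich motives.
\newblock arXiv:2412.03382.

\bibitem[SGA1]{SGA1}
A.~Grothendieck.
\newblock {\em Rev\^etements \'etales et groupe fondamental}.
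\newblock Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Sta]{stacks}
The Stacks Project Authors.
\newblock The Stacks Project.
\newblock {\tt https://stacks.math.columbia.edu}.

\bibitem[Thu07]{Th}
A.~Thuillier.
\newblock G\'eom\'etrie toro\"{\i}dale et g\'eom\'etrie analytique non archim\'edienne.
\newblock {\em Manuscripta Math.}, 123(4):381--451, 2007.

\bibitem[Vir10]{Vi}
O.~Viro.
\newblock Hyperfields for tropical geometry I. Hyperfields and dequantization.
\newblock arXiv:1006.3034.

\end{thebibliography}
\end{document}
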